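# Universal confinement in the parabolic Anderson model with bounded potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ solve $\partial_tu=\Delta u+\xi u$ on $\mathbb Z^d$ with $u(0,\cdot)\equiv1$, where $\xi$ is i.i.d., non-degenerate and bounded from above. Assuming nothing else about $\xi$, we prove that the random walk paths which carry the first moment of $u(t,0)$ fill a solid Euclidean ball. Their local times and endpoints are governed by a single radial profile. The same profile gives the spatial correlations of $u(t,\cdot)$, which are therefore asymptotically rotation invariant. In the class of Biskup and König, the radius and the profile are deterministic. The ball theorem was previously known for Bernoulli traps. The proof shows that the principal eigenfunction almost minimizes a deterministic functional in all regions of space simultaneously.

## 1. Introduction and statement of results

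### 1.1 Model and motivation

The parabolic Anderson model is the Cauchy problem
$$\partial_tu(t,x)=\Delta u(t,x)+\xi(x)u(t,x),\qquad u(0,x)=1,\qquad x\in\mathbb Z^d .$$
Here $d\ge1$, $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$, and $\xi$ is an i.i.d. field with expectation $\langle\cdot\rangle$. A diffusion constant can be removed by rescaling $t$ and $\xi$.

Let $X$ be the walk with generator $\Delta$, and let $l_t(x)$ be its local times. Put
$$\Phi(\ell)=-\log\langle e^{\ell\xi(0)}\rangle\quad(\ell>0),\qquad\Phi(0)=0 .$$
By the Feynman–Kac formula, $\langle u(t,0)\rangle$ is the normalizing constant of the *annealed path measure*
$$\mathbb Q_t(dX)=\frac1{\langle u(t,0)\rangle}\exp\Big\{-\sum_x\Phi(l_t(x))\Big\}\,\mathbb P_0(dX).$$

Biskup and König [BK] found the logarithmic asymptotics of the moments for potentials that are bounded from above and satisfy a scaling assumption. Their analysis suggests that the moments come from a single island of a preferred shape. They left three questions about this picture open [BK, §§2.3, 2.5]. Is the walk confined to the island? On what scale does its endpoint fluctuate? What is the correlation structure of $u(t,\cdot)$?

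We answer these questions in every dimension and without the scaling assumption.

### 1.2 Assumptions

Our standing assumption is
$$\xi(0)\in[-\infty,0]\ \text{ is non-degenerate},\qquad \operatorname{esssup}\xi(0)=0. \tag{1.1}$$
Hard traps are allowed, with no percolation condition. So are bounded potentials of the boundary class $\gamma=1$ of [BK], and laws with no regular tail behavior at all. Only Theorem 1.4 assumes more.

### 1.3 Main results

Write $B(y,r)=\{x\in\mathbb Z^d:|x-y|\le r\}$, where $|\cdot|$ is the Euclidean norm. The theorems involve a random center $Z_t\in\mathbb Z^d$, a random scale $A_t$ and a random profile $G_t$. They are constructed in Section 4, on an extension of the probability space of $\mathbb Q_t$.

#### 1.3.1 The range

**Theorem 1.1.** *Assume (1.1) and let $R_t=\max_{s\le t}|X_s-Z_t|$. For every $\varepsilon>0$,*
$$\lim_{t\to\infty}\mathbb Q_t\Big(B\big(Z_t,(1-\varepsilon)R_t\big)\subset\{X_s:s\le t\}\subset B(Z_t,R_t)\Big)=1 .$$
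*Moreover, $R_t/\log t\to\infty$ in probability, and $R_t\le Ct^{1/(d+2)}$ with probability tending to one.*

#### 1.3.2 Local times and endpoints

A *profile* is a non-negative, radial, non-increasing $G\in H^1(\mathbb R^d)$ with $\|G\|_2=\|\nabla G\|_2=1$ that minimizes
$$\mathcal E_F(v)=\int|\nabla v|^2+\int F(v^2),\qquad\|v\|_2=1,$$
for some concave $F$ with $F(0)=0$ and $-Cy^{1+2/d}\le F(y)\le C$.

Let $\mathcal L_t=t^{-1}\int_0^t\delta_{(X_s-Z_t)/A_t}\,ds$ be the rescaled occupation measure.

**Theorem 1.2.** *Assume (1.1). Then $A_t\to\infty$ in probability, and all $G_t$ take values in one set of profiles that is compact in $L^1\cap L^2$. If $G_t$ converges in law to $G$ along a sequence $t\to\infty$, then along this sequence*
$$\Big(G_t,\ \mathcal L_t,\ \frac{X_0-Z_t}{A_t},\ \frac{X_t-Z_t}{A_t}\Big)\Longrightarrow\big(G,\ G(x)^2dx,\ Y,\ Y'\big).$$
*Given $G$, the variables $Y,Y'$ are independent with density $G/\|G\|_1$.*

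#### 1.3.3 Correlations

**Theorem 1.3.** *Assume (1.1). Then, uniformly in $x\in B(0,t)$,*
$$\frac{\langle u(t,0)u(t,x)\rangle}{\langle u(t,0)^2\rangle}=\mathbb Q_{2t}\Big[(G_{2t}*G_{2t})\big(x/A_{2t}\big)\Big]+o(1).$$

In particular, the correlation is asymptotically a function of $|x|$ alone.

#### 1.3.4 Regularly varying potentials

Suppose that $\Phi$ is regularly varying with index $\gamma\in[0,1)$. This is the class treated in [BK]. Define $\alpha_t$ by $\alpha_t^{d+2}\Phi(t/\alpha_t^d)=t$, and consider the problem
$$\min\Big\{\int|\nabla v|^2+\int_{\{v\neq0\}}|v|^{2\gamma}:\ \|v\|_2=1\Big\}. \tag{1.2}$$
It has exactly one non-negative, radial, non-increasing minimizer $G_\gamma$, whose support is a ball of finite radius $\rho_\gamma$. For $\gamma>0$ this is due to Schmidt [Sc]. For $\gamma=0$, $G_\gamma$ is the principal Dirichlet eigenfunction of the ball of optimal radius.

**Theorem 1.4.** *In this setting, as $t\to\infty$:*

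1. *$R_t/\alpha_t\to\rho_\gamma$ in probability.*
2. *Theorem 1.2 holds along all $t$, with $\alpha_t$ in place of $A_t$ and $G_\gamma$ in place of $G_t$ and $G$. In particular, $X_t/\alpha_t\Rightarrow Y'-Y$.*
3. *$\langle u(t,0)\,u(t,\lfloor\alpha_{2t}x\rfloor)\rangle/\langle u(t,0)^2\rangle\to(G_\gamma*G_\gamma)(x)$ for every $x\in\mathbb R^d$.*

Section 2 discusses the method and the literature. Section 3 proves the comparison principle on which everything rests. Theorems 1.2 and 1.3 are proved in Section 4, and Theorems 1.1 and 1.4 in Section 5.

## 2. Heuristics, literature remarks, and open problems

### 2.1 Heuristic derivation

Let $V=-\xi$ and $\omega(\ell)=\Phi(\ell)/\ell$. Under the annealed law, $V$ is tilted by roughly $e^{-t\lambda}$, where $\lambda$ is the lowest eigenvalue of $-\Delta+V$ in a large box. Let $g$ be the eigenfunction, normalized so that $g^2$ approximates the local times.

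Resampling $V$ in a region $U$ replaces $Vh^2$ by $\Phi(h^2)$ in the energy of any test function $h$. A typical potential cannot do much worse than this competitor. Conversely, the level sets of $g$ have small boundaries, so there are few candidates for them. Hence $V$ can be much smaller than $\omega(g^2)$ on these sets only at a corresponding cost in probability.

Together, these facts make $g$ an almost minimizer of $\sum|\nabla g|^2+\sum\Phi(g^2)$ in every region. On the scale set by its own kinetic energy, $g$ is therefore radial.

The range can be much larger than this scale. Far from the center, $g$ decays at rate $\sqrt{\omega(g^2)-\lambda}$. Because $\xi$ is bounded from above, this rate is small, and slow decay does not feel the anisotropy of the lattice. So the level sets stay round until $g^2$ is of order one, where the range ends.

### 2.2 An application: self-attractive random walks

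For $0<\gamma<1$, the function $\Phi(\ell)=\ell^\gamma$ comes from a one-sided stable law. Theorem 1.4 thus describes the walk with weight $\exp\{-\sum_xl_t(x)^\gamma\}$. It fills a ball of radius $\rho_\gamma t^\nu$, where $\nu=(1-\gamma)/(d+2-d\gamma)$, and its endpoint has a limit law on this scale. This confirms, in continuous time, the prediction in [BK, §2.3].

### 2.3 Relation to earlier work

For Bernoulli traps, the first moment was computed by Donsker and Varadhan [DV]. Confinement was proved, for random walk or its Brownian analogue, by Schmock [Sm] in $d=1$, by Bolthausen [Bo] and Sznitman [Sz] in $d=2$, and by Povel [Po] in $d\ge3$. Bolthausen's conjecture that the walk fills the ball in $d\ge3$ was settled by Ding, Fukushima, Sun and Xu [DFSX] and by Berestycki and Cerf [BC]. Theorem 1.1 contains the continuous-time version of these ball theorems, and our proof does not use them.

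Van der Hofstad, König and Mörters [HKM] classified potentials with regular tails. For their almost bounded class, Grüninger and König [GK] identified the shape of the potential that carries the first moment. Gärtner and den Hollander [GH] found the correlations for double-exponential tails. For localization in a fixed realization of $\xi$, see [GKM, BKS, DX].

Several of our tools have precedents. Environment switching is central in [DFSX], and coarse-graining of profiles in [Bo, BC]. Strict subadditivity by dilation goes back to Lions [Li]. Section 5 adapts the comparison arguments of Alt and Caffarelli [AC], Agmon's weights [Ag], and the De Giorgi–Stampacchia truncation [St]. The main new ingredient is Proposition 3.3, which makes these deterministic tools available for an arbitrary law of $\xi$.

### 2.4 Discussion and open problems

(1) *Rates.* We obtain no rate in Theorem 1.1. For Bernoulli traps, [DFSX, BC] give a polynomial one.

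(2) *Randomness of the radius.* Without regular variation, several minimizers may compete. We do not claim that $R_t$ or $G_t$ is then asymptotically deterministic.

(3) *Unbounded potentials.* For sufficiently heavy tails the decay rate in Section 2.1 is not small, and we do not expect a Euclidean ball.

## 3. Preliminaries

Throughout, $t$ is large, $V=-\xi$, $\infty\cdot0=0$, and
$$a=t^{1/(d+2)} .$$
Constants $c,C$ depend only on $d$ and the law of $\xi(0)$, unless stated otherwise. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $\ell^2(\mathbb Z^d)$, and $\mathcal D(f)=\sum_{\rm edges}(\nabla f)^2$. We often use the Gagliardo–Nirenberg inequality
$$\sum|f|^{2+4/d}\le C\|f\|^{4/d}\,\mathcal D(f). \tag{3.1}$$

The function $\Phi$ is concave, and $\omega(\ell)=\Phi(\ell)/\ell$ decreases to zero by (1.1). The quantity $-\ell^2\omega'(\ell)=\Phi(\ell)-\ell\Phi'(\ell)$ is non-decreasing. It is positive, being the relative entropy of the law of $V(0)$ tilted by $e^{-\ell V(0)}$. Hence
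$$\omega(\ell)-\omega(\ell')\ge c_0\big(1/\ell-1/\ell'\big),\qquad1\le\ell\le\ell'. \tag{3.2}$$

### 3.1 Reduction to a box

Let $\Lambda=[-t^3,t^3]^d\cap\mathbb Z^d$. Let $\mathfrak h=-\Delta+V$ act on $\{x\in\Lambda:V(x)<\infty\}$ with Dirichlet boundary conditions. Its quadratic form is $E_V(f)=\mathcal D(f)+\sum Vf^2$, and its two lowest eigenvalues are $\lambda\le\lambda_2$.

Let $g\ge0$ be a principal eigenfunction with $\|g\|^2=t$, and put $\phi=g/\sqrt t$. For every function $\psi$,
$$E_V(\psi g)-\lambda\|\psi g\|^2=\mathcal D_g(\psi):=\sum_{\{x,y\}:\,x\sim y}g(x)g(y)\big(\psi(x)-\psi(y)\big)^2. \tag{3.3}$$

Let $\mathbb M_t$ be the joint law of $(V,X)$ proportional to
$$\operatorname{Prob}(dV)\sum_{x\in\Lambda}\mathbb P_x(dX)\,e^{-\int_0^tV(X_s)ds}\,\mathbf 1\{X_s\in\Lambda\text{ for all }s\le t\}.$$
Given $V$, the total weight of the paths satisfies
$$e^{-t\lambda}\le(\mathbf 1,e^{-t\mathfrak h}\mathbf 1)\le|\Lambda|e^{-t\lambda}. \tag{3.4}$$
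Thus the $V$-marginal of $\mathbb M_t$ is at most $|\Lambda|$ times the probability measure $\widetilde{\mathbb P}\propto e^{-t\lambda}\operatorname{Prob}$.

**Lemma 3.1.** *The total variation distance between $\mathbb Q_t$ and the $\mathbb M_t$-law of $X-X_0$ tends to zero. Also, $\mathbb M_t(\operatorname{dist}(X_0,\Lambda^c)\le t^2)\to0$.*

*Proof.* Keeping the walk in a large fixed box on which $V$ is small shows that $\langle u(t,0)\rangle\ge e^{-o(t)}$. Paths that move farther than $t^2$ have $\mathbb P_0$-probability at most $e^{-t}$, so they are negligible. Every other path stays in $\Lambda$ from each starting point at distance more than $t^2$ from $\Lambda^c$. These starting points form a fraction $1-O(1/t)$ of $\Lambda$. ∎

### 3.2 A lattice variational problem

Define
$$E(f)=\mathcal D(f)+\sum\Phi(f^2),\qquad\chi=\inf\big\{E(f)/\|f\|^2:\ f\text{ finitely supported},\ 0<\|f\|^2\le t\big\}.$$
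Since $\omega$ decreases, the ratio does not increase when $f$ is multiplied by a constant greater than one.

**Lemma 3.2.**

(a) *There is an $h$ supported in $\Lambda$ with $\|h\|^2=t$ and $E(h)\le t\chi+1$.*

(b) *As $t\to\infty$, $\chi\to0$. There is a $c_1>0$ such that*
$$\omega(\ell)-\chi\ge a^{-2}\quad(\ell\le c_1a^2),\qquad\omega(\ell)-\chi\ge a^{-2}-C(\ell/t)^{2/d}\quad(\ell>0). \tag{3.5}$$

(c) *If $\|f\|^2\le t/2$, then $E(f)-\chi\|f\|^2\ge\mathcal D(f)/(2d)$.*

*Proof.* (a) Take $f\ge0$ with $\|f\|^2=t$ and $E(f)\le t\chi+\frac12$. Cut it into its restrictions $f_j$ to the cubes of a randomly shifted tiling of side $\lfloor t^3\rfloor$. On average, $\sum_jE(f_j)\le E(f)+Ct^{-2}$. So some piece has $E(f_j)/\|f_j\|^2\le\chi+1/t$. Translate it into $\Lambda$ and normalize it.

(b) For $\ell\le t$, test with the principal Dirichlet eigenfunction of a cube of side $\lfloor(t/\ell)^{1/d}\rfloor$. Jensen's inequality for $\Phi$ gives
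$$\chi\le\omega(\ell)+C(\ell/t)^{2/d}. \tag{3.6}$$
Taking $\ell=\sqrt t$ shows that $\chi\to0$, so (3.6) also holds for $\ell>t$. By (3.2) and (3.6),
$$\omega(c_1a^2)\ge\omega(2c_1a^2)+\frac{c_0}{2c_1a^2}\ge\chi+\Big(\frac{c_0}{2c_1}-C(2c_1)^{2/d}\Big)a^{-2}.$$
For small $c_1$ this gives the first bound in (3.5). The second follows from the first and (3.6).

(c) Some direction, say the first, carries at least $\mathcal D(f)/d$ of the Dirichlet energy. Let $f'(x)=f(\lfloor x_1/2\rfloor,x_2,\dots,x_d)$. This doubles the squared norm and the $\Phi$-term, while $\mathcal D(f')\le(2-1/d)\mathcal D(f)$. Now use $E(f')\ge\chi\|f'\|^2$. ∎

### 3.3 The comparison principle

Fix $0<\delta\le\delta_0:=1/(10(d+2))$ and set
$$\tau=t^\delta,\qquad\theta=\tau^{-1/4},\qquad L=(\log t)^2,\qquad\hat\omega(\ell)=\omega\big((1+\theta)(\ell\vee\tau^2)\big).$$
For $U\subset\Lambda$ define
$$D(U)=\sup_f\Big\{\sum f^2\big(\hat\omega(f^2)-V\big)-\sum_{\rm edges}\min\big(\theta(\nabla f)^2,L\big)\Big\}\ \ge0,$$
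where $f$ is supported in $U$ and $0\le f\le2\sqrt t$. This measures how atypically small $V$ is in $U$.

Let $|\partial U|$ be the number of edges with exactly one endpoint in $U$. Put $\beta(U)=0$ if $U=\Lambda$, or if $U=\Lambda\setminus B(y,r)$ with $y\in\Lambda$ and $r\in\mathbb N_0$. Otherwise put $\beta(U)=|\partial U|$.

**Proposition 3.3.** *Let $\Omega$ be the event that*
$$t\lambda+D(U)\le\mathcal D(h)+\sum_{\Lambda\setminus U}Vh^2+\sum_U\Phi(h^2)+L\big(1+\beta(U)\big) \tag{3.7}$$
*for all $U\subset\Lambda$ and all $h$ supported in $\Lambda$ with $\|h\|^2=t$. Then $\mathbb M_t(\Omega^c)\le t^Ce^{-L}$.*

*Proof.* It suffices to bound $\widetilde{\mathbb P}(\Omega^c)$.

*Step 1: a union bound.* Let $s_0=0$ and $s_k=\tau^2(1+\theta/2)^{k-1}$ for $k\ge1$, up to the first value above $4t$. A *pattern* is a function $m$ with values in $\{s_k\}$ that vanishes outside $\Lambda$. Let $j(m)$ count the edges across which $m$ changes.

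A pattern is determined by these edges and the pair of values on each of them. Therefore
$$\sum_me^{-Lj(m)}\le(1+e^{-L})^{t^C}\le2 .$$
In the same way, $\sum_Ue^{-L\beta(U)}\le t^C$.

For $m$ supported in $U$, the variable $Y(m)=\sum(\Phi(m)-Vm)$ depends only on $V|_U$ and satisfies $\langle e^{Y(m)}\rangle=1$. Let $\mathcal Z_U$ be the average of $e^{-t\lambda}$ over $V|_U$, with the rest of $V$ fixed. Since $\mathcal Z_U$ is independent of $V|_U$,
$$\widetilde{\mathbb E}\big[e^{t\lambda+Y(m)}\mathcal Z_U\big]\le\frac{\langle e^{Y(m)}\mathcal Z_U\rangle}{\langle e^{-t\lambda}\rangle}=1 .$$
By Markov's inequality, outside an event of probability $t^Ce^{-L}$ we have, for all such pairs $(U,m)$,
$$t\lambda+Y(m)-Lj(m)\le-\log\mathcal Z_U+L(1+\beta(U)).$$
Averaging $e^{-t\lambda}\ge e^{-E_V(h)}$ over $V|_U$ bounds $-\log\mathcal Z_U$ by the first three terms on the right of (3.7). It remains to show that $D(U)\le\max_m[Y(m)-Lj(m)]$.

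*Step 2: unbiased rounding.* Let $f$ be admissible for $D(U)$. We may assume that $f=0$ where $V=\infty$. Let $n$ be piecewise linear with $n(s_k)=k$. With a single variable $\zeta$, uniform on $[0,1)$, define the random pattern
$$m(x)=s_{\lfloor n(f(x)^2)+\zeta\rfloor}.$$
Then $\mathbb E_\zeta m=f^2$ and $m\le(1+\theta/2)(f^2\vee\tau^2)$. By (3.2),
$$\mathbb E_\zeta\Phi(m)\ge f^2\omega\big((1+\theta/2)(f^2\vee\tau^2)\big)\ge f^2\hat\omega(f^2)+c\,\theta\min(1,f^2/\tau^2). \tag{3.8}$$

On $[0,p]$, the function $q\mapsto n(q^2)$ has slope at most $6(\theta\tau)^{-1}\min(1,p/\tau)$. Consider an edge on which the larger value of $f$ is $p$. The probability that $m$ changes across it is at most $\min(1,|\nabla n(f^2)|)$. By Young's inequality, $L$ times this probability is at most
$$\min\big(\theta(\nabla f)^2,L\big)+9L^2\theta^{-3}\tau^{-2}\min(1,p^2/\tau^2).$$
Since $L^2\theta^{-3}\tau^{-2}=o(\theta)$, the last terms are absorbed by the gain in (3.8). Thus $\mathbb E_\zeta[Y(m)-Lj(m)]$ is at least the expression in the definition of $D(U)$. ∎

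Define the lowered functional
$$\widehat E(f)=(1-\theta)\mathcal D(f)+\sum f^2\hat\omega(f^2).$$
For $f$ admissible for $D(U)$ we have
$$\widehat E(f)\le E_V(f)+D(U). \tag{3.9}$$
The next lemma shows that little is lost in passing from $E$ to $\widehat E$.

**Lemma 3.4.** *For finitely supported $f\ge0$,*
$$\widehat E(f)-\chi\|f\|^2\ge\begin{cases}a^{-2}\|f\|^2-C\mathcal D(f)&\text{if }\|f\|^2\le2t,\\-C\theta\,\mathcal D(f)&\text{if }\|f\|^2\le t,\\ \mathcal D(f)/(4d)&\text{if }\|f\|^2\le t/2.\end{cases}$$

*Proof.* The bounds (3.5) also hold for $\hat\omega$, with adjusted constants. With (3.1), this gives the first line.

For the others, let $\Psi(\ell)=\Phi(\ell)-\chi\ell$ and $N(q)=Ct^{-2/d}q^{2+4/d}$. We claim that
$$q^2\big(\hat\omega(q^2)-\chi\big)\ge(1-3\theta)\Psi\big((q-\tau)_+^2\big)-3\theta N(q),\qquad q\ge0. \tag{3.10}$$
For $q\le\tau$ the left side is non-negative, so the claim holds.

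For $q>\tau$, put $y_0=(q-\tau)^2$, $y=(1+\theta)q^2$ and $y_1=\max(2y,c_1a^2)$. Then $y=(1-p)y_0+py_1$ with
$$p\le\frac{2(\theta q^2+2q\tau)}{y_1}\le\theta+\frac{C\tau}a\le2\theta .$$
By (3.5), both $\Psi(y_0)$ and $\Psi(y_1)$ are at least $-N(q)$. Concavity therefore gives $\Psi(y)+N(q)\ge(1-2\theta)(\Psi(y_0)+N(q))$. The left side of (3.10) equals $\Psi(y)/(1+\theta)$, and the claim follows.

Let $f^\circ=(f-\tau)_+$, so that $\mathcal D(f^\circ)\le\mathcal D(f)$. Summing (3.10) and using (3.1) gives
$$\widehat E(f)-\chi\|f\|^2\ge(1-C\theta)\mathcal D(f)+(1-3\theta)\sum\Psi\big((f^\circ)^2\big).$$
If $\|f\|^2\le t$, the last sum is at least $-\mathcal D(f)$, by the definition of $\chi$. If $\|f\|^2\le t/2$, it is at least $-(1-\frac1{2d})\mathcal D(f)$, by Lemma 3.2(c). ∎

## 4. Proof of Theorems 1.2 and 1.3

### 4.1 The spectral gap

We let the eigenfunction define its own scale. Put
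$$K=\mathcal D(g),\qquad A=\sqrt{t/K},\qquad\ell_*=t/A^d,\qquad\Theta=t(\chi-\lambda).$$
Let $z$ be a lattice point nearest to the barycenter of $g^2$.

**Proposition 4.1.** *Uniformly on $\Omega$, we have $A\to\infty$ and*
$$K\ge ca^d,\qquad cK\le\Theta\le CK,\qquad\lambda_2-\lambda\ge cA^{-2}, \tag{4.1}$$
$$\sum_xe^{c|x-z|/A}g(x)^2\le Ct. \tag{4.2}$$

In particular, $A\le Ca$, $\ell_*\ge ca^2$ and $L=o(K)$.

*Proof.* Let $D=D(\Lambda)$. By (3.7) and Lemma 3.2(a), $D\le\Theta+2L$. So (3.9) gives
$$\widehat E(\sqrt\kappa\,g)-\kappa t\chi\le(1-\kappa)\Theta+2L,\qquad0<\kappa\le2. \tag{4.3}$$
We combine this with Lemma 3.4 for three values of $\kappa$.

- For $\kappa=1$ we get $a^d-CK\le2L$, so $K\ge ca^d$. We also get $(1-\theta)K\le t\chi+2L=o(t)$, so $A\to\infty$.
- For $\kappa=2$ we get $\Theta\le CK+2L$.
- For $\kappa=\frac12$ we get $K/(8d)\le\Theta/2+2L$.

For the gap, choose $f_1,f_2\ge0$ with disjoint supports, $\|f_i\|^2=t$ and $E_V(f_i)\le t\lambda_2$. If the second eigenfunction changes sign, take multiples of its positive and negative parts. Otherwise its support is disjoint from that of $g$, and we take multiples of its modulus and of $g$.

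Put $K'=\mathcal D(f_1)+\mathcal D(f_2)\ge\mathcal D(f_1+f_2)$. Testing $D$ with $\sqrt\kappa(f_1+f_2)$ yields
$$\sum_{i=1,2}\big[\widehat E(\sqrt\kappa f_i)-\kappa t\chi\big]\le2\kappa t(\lambda_2-\lambda)+(1-2\kappa)\Theta+2L .$$
Lemma 3.4, for $\kappa=\frac12$ and $\kappa=1$, now gives
$$\frac{K'}{8d}\le t(\lambda_2-\lambda)+2L,\qquad\Theta\le2t(\lambda_2-\lambda)+C\theta K'+2L .$$
Hence $t(\lambda_2-\lambda)\ge cK$.

By (3.3), the gap is a Poincaré inequality $\mathcal D_g(\psi)\ge cK\operatorname{Var}_{\phi^2}(\psi)$. We deduce (4.2) as in [AS]. Let $M(s)$ be the moment generating function of a centered coordinate under $\phi^2$. Taking $\psi=e^{sx_i/2}$ gives $M(s)(1-CA^2s^2)\le M(s/2)^2$ for $|s|\le1$. Iterating this bound gives $M(s)\le C$ for $|s|\le c/A$. ∎

The gap also implies that, for $f\ge0$ supported in $\Lambda$ with $\|f\|^2=t$,
$$\|f-g\|^2\le CA^2\big(E_V(f)-t\lambda\big). \tag{4.4}$$

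### 4.2 The limiting profile

Define the rescaled eigenfunction and the rescaled nonlinearity by
$$\bar g(x)=\ell_*^{-1/2}g\big(z+\lfloor Ax\rfloor\big),\qquad F_t(y)=A^2y\big(\omega(\ell_*y)-\chi\big),\qquad F_t(0)=0 .$$
Then $\|\bar g\|_2=1$. The function $F_t$ is concave, and $F_t(y)\ge-Cy^{1+2/d}$ by (3.5).

We use the Brothers–Ziemer theorem [BZ], in the form given in [BF, Theorem 1]. Let $G\in H^1(\mathbb R^d)$ be non-negative, with symmetric decreasing rearrangement $G^*$. Suppose that $\|\nabla G\|_2=\|\nabla G^*\|_2$ and that $\{0<G^*<\operatorname{esssup}G^*,\ \nabla G^*=0\}$ is a null set. Then $G$ is a translate of $G^*$.

**Proposition 4.2.** *Every sequence of times $t\to\infty$ and potentials in $\Omega$ has a subsequence with the following properties.*

(a) *The $F_t$ are uniformly bounded from above and converge locally uniformly on $(0,\infty)$ to a concave $F$. There is a $y_0>0$ with $F_t(y_0)<0$ for all $t$.*

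(b) *$\bar g$ converges in $L^1\cap L^2$ to a profile $G$ that minimizes $\mathcal E_F$.*

(c) *Let $\rho\in(0,\infty]$ be the radius of the support of $G$. If $\rho<\infty$, then $F(y)/y\to\infty$ as $y\downarrow0$.*

*Proof.* Constants in this proof may depend on the subsequence.

*Compactness.* The multilinear interpolant of $\bar g$ has Dirichlet integral at most $1$ and lies within $O(1/A)$ of $\bar g$ in $L^2$. By (4.2) and the Sobolev embedding, we may assume that $\bar g\to G$ almost everywhere and in $L^p$ for $1\le p\le2+4/d$. The limit satisfies $\|G\|_2=1$ and $\|\nabla G\|_2\le1$, and $G^2$ has barycenter $0$.

Define $\hat F_t$ like $F_t$, with $\hat\omega$ in place of $\omega$. Dividing (4.3) for $\kappa=1$ by $K$ gives
$$\int\hat F_t(\bar g^2)\le-1+o(1). \tag{4.5}$$
If $F_t(y)\ge0$ for some $y\ge1$, then $\hat F_t\ge0$ on $[0,y/2]$. The left side of (4.5) is then at least $-C\int_{\{\bar g^2>y/2\}}\bar g^{\,2+4/d}$, which is small when $y$ is large. Hence $F_t(y_0)<0$ for some fixed $y_0$.

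Concavity and the lower bound at $2y_0$ now give $F_t\le C$ on $[0,\infty)$. This proves (a). Fatou's lemma, applied to $\hat F_t(\bar g^2)+C\bar g^{\,2+4/d}\ge0$, turns (4.5) into
$$\mathcal E_F(G)\le\|\nabla G\|_2^2-1\le0. \tag{4.6}$$

*Minimality.* We claim that $\mathcal E_F(v)\ge0$ whenever $v\in H^1$ and $\|v\|_2\le1$.

First let $v$ be Lipschitz and compactly supported, with $\|v\|_2<1$. Put $f(x)=\sqrt{\ell_*}\,v((x+\zeta)/A)$, with $\zeta$ uniform on $[0,1]^d$. For large $t$ we have $\|f\|^2\le t$, so $E(f)\ge\chi\|f\|^2$. Averaging over $\zeta$ gives $\|\nabla v\|_2^2+\int F_t(v^2)\ge0$, and bounded convergence applies.

For general $v\ge0$, use this for $(v_k-\eta)_+$, where $v_k\in C_c^\infty$ converge to $v$ in $H^1$ and $|\{v=\eta\}|=0$. Let $k\to\infty$ and then $\eta\downarrow0$. The first limit is justified by $F\le C$. The second is justified by the bound $F(y')\le F(y)_++Cy$ for $y'\le y$.

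Together with (4.6), the claim shows that $G$ is a minimizer and $\|\nabla G\|_2=1$.

*Symmetry.* By the Pólya–Szegő inequality, $G^*$ is also a minimizer and $\|\nabla G^*\|_2=\|\nabla G\|_2$. For $0<r<\rho$ let $W(r)=F'(G^*(r)^2)$, using the right derivative. This function is non-decreasing. Also $W(G^*)^2$ is integrable, since $F(2y)-F(y)\le yF'(y)\le F(y)$.

A concave function lies below its tangents. Hence $G^*$ minimizes $\int|\nabla v|^2+Wv^2$ among normalized $v$ that vanish where $G^*$ does. For some constant $\lambda'$, the flux $J(r)=r^{d-1}\partial_rG^*\le0$ therefore satisfies
$$J'=r^{d-1}(W-\lambda')G^*\qquad\text{on }(0,\rho).$$
Suppose that $J(r_0)=0$. If $W(r_0)>\lambda'$, then $J>0$ just after $r_0$, which is impossible. So $W\le\lambda'$ on $(0,r_0)$. This forces $J=0$ there, so $G^*(r_0)=\sup G^*$.

The Brothers–Ziemer theorem thus applies. Since the barycenter is $0$, we get $G=G^*$. This proves (b).

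Finally, suppose that $F(y)/y$ stays bounded as $y\downarrow0$ and that $\rho<\infty$. Extend $W$ by the finite value $F'(0)$ on $[\rho,\infty)$. The tangent argument now applies to all normalized $v$, so the linear equation for $G$ holds across $r=\rho$. Uniqueness for this ODE contradicts $G>0$ on $(0,\rho)$. This proves (c). ∎

### 4.3 Proof of Theorem 1.2

Take $\delta=\delta_0$, and let $\mathcal G$ be the set of all limits in Proposition 4.2. It is compact in $L^1\cap L^2$ by a diagonal argument, and $\sup_\Omega\operatorname{dist}(\bar g,\mathcal G)\to0$.

Let $G_t$ be a measurably chosen point of $\mathcal G$ nearest to $\bar g$. Set $A_t=A$ and $Z_t=z-X_0$. By Lemma 3.1, we can couple $\mathbb Q_t$ and $\mathbb M_t$ so that the paths agree, up to translation, with probability $1-o(1)$. It therefore suffices to work under $\mathbb M_t(\cdot\,|\,V)$ with $V\in\Omega$.

By (4.1), for $t/2\le s\le t$,
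$$e^{-s\mathfrak h}(x,y)=e^{-s\lambda}\big[\phi(x)\phi(y)+O(e^{-cK})\big]. \tag{4.7}$$
Here $e^{-cK}$ is smaller than every power of $t$, and $(\phi,\mathbf 1)\ge1$. So, up to $o(1)$ in total variation, $X_0$ and $X_t$ are independent with law $\phi/(\phi,\mathbf 1)$.

Next let $|f|\le1$ and $0<s\le cA^{-2}$. Splitting a test function into its component along $\phi$ and the orthogonal part shows that the lowest eigenvalue of $\mathfrak h-sf$ is at least $\lambda-s(f,\phi^2)-CA^2s^2$. By (3.4) and the exponential Chebyshev inequality,
$$\mathbb M_t\Big(\frac1t\int_0^tf(X_s)\,ds>(f,\phi^2)+\varepsilon\ \Big|\ V\Big)\le|\Lambda|e^{-c\varepsilon^2K},\qquad0<\varepsilon<1 .$$
Apply this to rescaled bounded continuous functions and their negatives. Since $\bar g-G_t\to0$ in $L^1\cap L^2$, the theorem follows. ∎

### 4.4 Proof of Theorem 1.3

Use the box and the measure belonging to time $2t$, and let $u_\Lambda=e^{-t\mathfrak h}\mathbf 1$. The $V$-marginal of $\mathbb M_{2t}$ has density proportional to $\|u_\Lambda\|^2$.

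For all but a fraction $O(1/t)$ of the sites $y\in\Lambda$, the values of $u_\Lambda$ and $u(t,\cdot)$ at $y$ and at $y+x$ differ by at most $e^{-t}$. The remaining sites are controlled by $u_\Lambda\le u(t,\cdot)$ and the Cauchy–Schwarz inequality. Since $\langle u(t,0)^2\rangle\ge e^{-o(t)}$, stationarity gives
$$\frac{\langle u(t,0)u(t,x)\rangle}{\langle u(t,0)^2\rangle}=\mathbb M_{2t}\Big[\frac{(u_\Lambda,u_\Lambda(\cdot+x))}{\|u_\Lambda\|^2}\Big]+O(1/t).$$
On $\Omega$, (4.7) shows that the ratio in brackets equals
$$(\phi,\phi(\cdot+x))+o(1)=\int\bar g(y)\,\bar g(y+x/A)\,dy+o(1).$$
Replacing $\bar g$ by $G_{2t}$ costs $o(1)$, uniformly in $x$. ∎

## 5. Proof of Theorems 1.1 and 1.4

### 5.1 Reduction to two radii

Fix a small $\varepsilon>0$ and take $\delta=\min(\varepsilon,\delta_0)$. Let $\Omega'=\Omega\cap\{\operatorname{dist}(z,\Lambda^c)\ge t\}$. By Lemma 3.1, (4.2) and (4.7), $\mathbb M_t(\Omega')\to1$.

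Let $T(r)=\sum_{|x-z|>r}g(x)^2$, and let $\lambda^x$ be the lowest eigenvalue after $V(x)$ is set to $\infty$. Define two radii:

- $r_{\rm out}$ is the least integer $r$ with $T(r)\le1/\tau$.
- $r_{\rm in}$ is the largest integer $r$ such that $t(\lambda^x-\lambda)\ge L$ for all $x\in B(z,r)$.

**Proposition 5.1.** *Uniformly on $\Omega'$, for large $t$,*
$$r_{\rm out}\le(1+C\varepsilon)\,r_{\rm in},\qquad r_{\rm out}=O(a),\qquad r_{\rm in}/\log t\to\infty .$$

*Proof of Theorem 1.1.* Fix $V\in\Omega'$. By (3.4), the walk avoids a given $x\in B(z,r_{\rm in})$ with probability at most $|\Lambda|e^{-L}$. By a union bound, it covers this ball with probability $1-o(1)$.

Let $B=B(z,r_{\rm out}+1)$. Let $\lambda_B$ and $\phi_B\ge0$ be the principal Dirichlet eigenvalue and normalized eigenfunction of $-\Delta+V$ in $B$. Taking $\psi=\mathbf 1_B$ in (3.3) gives $t(\lambda_B-\lambda)\le C/\tau$. By (4.4),
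$$(\phi_B-\phi,\mathbf 1_B)^2\le\frac{C|B|}{\tau K}=o(1).$$
By (4.2) and Cauchy–Schwarz, $(\phi,\mathbf 1_{B^c})\le CA^{d/2}t^{-1/4}$. Nash's inequality gives $(\phi,\mathbf 1)\ge cA^{d/2}$. The paths that stay in $B$ therefore have weight at least
$$e^{-t\lambda_B}(\phi_B,\mathbf 1)^2=(1-o(1))\,e^{-t\lambda}(\phi,\mathbf 1)^2 .$$
By (4.7), this is asymptotically the total weight. So the walk stays in $B$ with probability $1-o(1)$. As $\varepsilon$ is arbitrary, Proposition 5.1 yields the theorem. ∎

To prove Proposition 5.1, it suffices to consider an arbitrary subsequence as in Proposition 4.2. Put $w=\omega-\lambda$ and $\hat w=\hat\omega-\lambda$. By (3.5) and (4.1),
$$w(\ell),\ \hat w(\ell)\ \ge\ cA^{-2}-C(\ell/t)^{2/d},\qquad\ell>0. \tag{5.1}$$
Choose $\eta_0$ so that the right side is at least $cA^{-2}/2$ for $\ell\le2\eta_0\ell_*$. Then, for $\tau^2\le\ell\le\eta_0\ell_*$,
$$c\max(A^{-2},\ell^{-1})\le w(\ell)\le\omega(\tau^2)=o(1),\qquad\ell'w(\ell')\le2\ell w(\ell)\quad(\ell'\le\ell). \tag{5.2}$$
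The bound $w(\ell)\ge c/\ell$ follows from (3.2) and $w(2\ell)\ge0$. The last inequality follows from the concavity of $\ell w(\ell)$ and $w(2\ell)\ge0$.

For $0<\eta\le\eta_0$, define levels and decay rates by
$$\ell_j=\eta\ell_*e^{-2j},\qquad\mu_j=\sqrt{w(\ell_j)},\qquad S=\sum_{0\le j<J}\frac1{\mu_j},$$
where $J$ is the last index with $\ell_J\ge\tau^3$. The $\mu_j$ increase, and $J\ge c\log t$. Together with (5.2), this gives
$$\frac{c\log t}{\mu_J}\le S\le C\sum_{j\ge0}\min\big(A,\sqrt{\ell_j}\big)\le Ca. \tag{5.3}$$
For the last step, note that $\ell_*/A^2=(a/A)^{d+2}$. Also,
$$A^2\mu_0^2=F_t(\eta)/\eta+\Theta/K. \tag{5.4}$$

The next two lemmas show that both radii are governed by the same sum $S$. In them, $C_\varepsilon$ does not depend on $\eta$, $r$ or $r'$.

**Lemma 5.2.** *For each $\eta\le\eta_0$ there is an $r'<\infty$, equal to $\rho$ if $\rho<\infty$, such that for large $t$*
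$$r_{\rm out}\le r'A+(1+C\varepsilon)S+C_\varepsilon/\mu_0 .$$

**Lemma 5.3.** *Let $0<r<\rho$, and let $\eta$ be small enough, depending on $\varepsilon$, $r$ and $G$. If $t$ is large and $rA\ge C_\varepsilon/\mu_0$, then*
$$r_{\rm in}\ge rA+(1-\varepsilon)S-C_\varepsilon/\mu_0 .$$

*Proof of Proposition 5.1.* Suppose first that $\rho<\infty$. Take $r=(1-\varepsilon)\rho$. By (5.4) and Proposition 4.2(c), we can choose $\eta$ so that $C_\varepsilon/\mu_0\le\varepsilon\rho A$ for large $t$. The two lemmas give
$$r_{\rm in}\ge(1-2\varepsilon)\rho A+(1-\varepsilon)S,\qquad r_{\rm out}\le(1+\varepsilon)\rho A+(1+C\varepsilon)S. \tag{5.5}$$

Now suppose that $\rho=\infty$. Since $1/\mu_0\le CA$, Lemma 5.3 applies for all large $r$. It follows that $r_{\rm in}/A\to\infty$. For one fixed choice of $r$ and $\eta$, the lemmas give $r_{\rm out}\le(1+C\varepsilon)r_{\rm in}+O(A)$, and the last term is negligible.

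In both cases $r_{\rm in}\ge(1-\varepsilon)S$ and $r_{\rm out}=O(A+S)$. The remaining assertions follow from (5.3) and $\mu_J\to0$. ∎

### 5.2 The upper bound

*Proof of Lemma 5.2.* For $\tau^3\le\ell\le\eta_0\ell_*$ put $\mu=\sqrt{w(\ell)}$ and $s(\ell)=c_2\ell\mu^{-d}$, where $c_2$ is a small constant. Then $s(\ell)\le t/2$. We first show that, for some $\eta_1=\eta_1(\varepsilon)\in(0,1)$ and all integers $r,n\ge0$,
$$T(r)\le\eta_1s(\ell)\quad\Longrightarrow\quad T(r+n)\le C_\varepsilon e^{-2(1-\varepsilon)\mu n}\,T(r). \tag{5.6}$$

*Step 1: the exterior has a high eigenvalue.* Let $r_1=r+1+\lceil1/\mu\rceil$ and $U=\Lambda\setminus B(z,r_1)$. Let $\psi$ be radial, equal to $1$ on $B(z,r+1)$, equal to $0$ on $U$, and linear in between. Apply (3.7) with $h$ proportional to $\psi g$. By (3.3),
$$D(U)\le2\mathcal D_g(\psi)+L\le C\mu^2T(r)+L .$$

For $y\le\ell/2$ we have $\hat w(y)\ge\mu^2$. Together with (5.1) and $(\ell/t)^{2/d}\le C\mu^2$, this gives
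$$\hat w(y)\ge\mu^2-C\mu^2(y/\ell)^{2/d},\qquad y>0 .$$
Let $f\ge0$ be supported in $U$ with $\|f\|^2=s=s(\ell)$. By (3.9) and (3.1), if $c_2$ is small,
$$E_V(f)-\lambda s+D(U)\ge\mu^2s+\big(1-\theta-Cc_2^{2/d}\big)\mathcal D(f)\ge\mu^2s .$$
By (5.2), $s\mu^2\ge c\ell\mu\ge c\sqrt\ell\gg L$. So, for small $\eta_1$, the lowest Dirichlet eigenvalue in $U$ is at least $\lambda+(1-\varepsilon)\mu^2$.

*Step 2: an Agmon estimate.* Let $n_x=(|x-z|-r_1)_+$, and now take $\psi(x)=\min(1,\mu n_x)\,e^{(1-\varepsilon)\mu n_x}$. By Step 1 and (3.3),
$$(1-\varepsilon)\mu^2\|\psi g\|^2\le\mathcal D_g(\psi)\le\sum_xg(x)^2\cdot\frac12\sum_{y\sim x}\big(\psi(y)-\psi(x)\big)^2 .$$
Recall that $\mu\to0$ and $r_1\to\infty$. For $n_x\ge1+1/\mu$, the last factor is at most $(1+o(1))(1-\varepsilon)^2\mu^2\psi(x)^2$. Elsewhere it is at most $C\mu^2$, and it vanishes on $B(z,r)$. Hence $\|\psi g\|^2\le C_\varepsilon T(r)$, which gives (5.6).

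*Step 3: iteration.* For fixed $\eta$, (5.4) shows that $s(\ell_0)/t$ is bounded away from zero. Also $T(r'A)/t\to\int_{|x|>r'}G^2$. So we can choose $r'$ as stated, with $T(\lceil r'A\rceil)\le\eta_1s(\ell_0)$.

Fix an integer $N\ge\varepsilon^{-1}(1+\log C_\varepsilon)$. For $j=0,N,2N,\dots$ below $J$, put $j'=\min(j+N,J)$. Then
$$s(\ell_j)/s(\ell_{j'})\le e^{2N}(\mu_{j'}/\mu_j)^d .$$
By (5.6), passing from $T\le\eta_1s(\ell_j)$ to $T\le\eta_1s(\ell_{j'})$ increases the radius by at most
$$(1+C\varepsilon)\frac N{\mu_j}+\frac C{\mu_j}\log\frac{\mu_{j'}}{\mu_j}.$$
By monotonicity, the first terms sum to at most $(1+C\varepsilon)(S+N/\mu_0)$. By (5.2), $\mu_{j'}/\mu_j\le2e^N$. So the second term is at most $C_\varepsilon(1/\mu_j-1/\mu_{j'})$, and these bounds telescope.

At the end, $T\le s(\ell_J)\le C\ell_J^{1+d/2}\le\tau^C$. One more use of (5.6) brings $T$ below $1/\tau$ within a further distance $C\delta\log t/\mu_J$. By (5.3), this is at most $C\varepsilon S$. ∎

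### 5.3 The lower bound

We compare $g$ with explicit barriers. The following lemma is proved in Section 5.5.

**Lemma 5.4.** *Let $V\in\Omega$ and $\Gamma>0$. Let $b:\mathbb Z^d\to\mathbb R$ be such that $b_+$ is supported in $\Lambda$ and $\|b_+\|^2\le t$. Suppose that*
$$q^2w(sq^2)-p^2\hat w(sp^2)-2(q-p)\Delta b(x)+\theta\sum_{y\sim x}\big(b(y)-b(x)\big)^2\le\Gamma^2 \tag{5.7}$$
*whenever $b(x)>g(x)$, $0\le p<q\le b(x)$ and $\frac12\le s\le1$. Then*
$$\max(b-g)\le C\Big(\Gamma^d\sum(b-g)_+\Big)^{1/(d+1)}+CL^2/\Gamma+1 .$$

*Proof of Lemma 5.3.* By (5.3), all barriers below are positive only within distance $O(a)$ of $z$, hence only in $\Lambda$.

*Step 1: the core.* Fix $r''\in(r,\rho)$ and put $k=G(r'')/2>0$. For $x_0\in B(z,rA)$ take
$$b(x)=k\sqrt{\ell_*}\Big(1-\frac{|x-x_0|^2}{(r''-r)^2A^2}\Big).$$
Since $G\ge2k$ on the ball of radius $r''$, we have $\|b_+\|^2\le t$.

The bounds $\sup_{t,y}F_t(y)<\infty$, (4.1) and (5.1) give (5.7) with $\Gamma=C'\sqrt{\ell_*}/A\ge c$. Here $C'\ge1$ depends on $r,r''$ and the subsequence. Since $\bar g\to G$ in $L^1$, we have $\sum(b-g)_+=o(\sqrt{\ell_*}A^d)$, uniformly in $x_0$.

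Lemma 5.4 yields $\max(b-g)=o(\sqrt{\ell_*})$. Thus, if $\eta\le k^2/4$,
$$g^2\ge\ell_0\quad\text{on }B(z,rA). \tag{5.8}$$

*Step 2: one step outward.* Let $M=M(\varepsilon)$ be large. Call $j$ *regular* if $w(\ell_j/M)\le(1+1/M)\,w(2\ell_j)$. We claim that, for regular $j<J$ and $\tilde r\ge4d/(\varepsilon\mu_j)$,
$$g^2\ge\ell_j\text{ on }B(z,\tilde r)\quad\Longrightarrow\quad g^2\ge\ell_{j+1}\text{ on }B\big(z,\tilde r+(1-\varepsilon)/\mu_j\big). \tag{5.9}$$

Write $\ell=\ell_j$, $\mu=\mu_j$ and $r_0=4d/(\varepsilon\mu)$. Take a site $x_1$ in the larger ball but outside the smaller one. Let $x_0\in\mathbb R^d$ lie on the segment from $z$ to $x_1$, at distance $\tilde r-r_0$ from $z$. Set
$$b(x)=\sqrt\ell\,\Big(\exp\big\{-(1+\tfrac\varepsilon2)\mu\,(|x-x_0|-r_0+1)_+\big\}-\frac\varepsilon{20}\Big).$$
This barrier has the following properties.

- $b\le g$ on $B(x_0,r_0)$, by hypothesis.
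- $\Delta b\ge\mu^2b_+$ outside $B(x_0,r_0)$, by Taylor expansion and $\mu\to0$.
- $b(x_1)\ge(e^{-1}+\varepsilon/10)\sqrt\ell$.
- $b>0$ on at most $C_\varepsilon\mu^{-d}$ sites. Hence $\|b_+\|^2\le C_\varepsilon\eta t\le t$ for small $\eta$.

We check (5.7). Regularity gives $\hat w(sp^2)\ge w(2\ell)\ge(1-1/M)\mu^2$. If $sq^2\ge\ell/M$, it also gives $w(sq^2)\le(1+1/M)\mu^2$. If $sq^2<\ell/M$, then (5.2) gives $q^2w(sq^2)\le8\ell\mu^2/M$. In both cases,
$$q^2w(sq^2)-p^2\hat w(sp^2)\le\mu^2(q^2-p^2)+\frac{9\ell\mu^2}M\le2(q-p)\Delta b(x)+\frac{9\ell\mu^2}M .$$
The last term in (5.7) is $O(\theta\ell\mu^2)$. So we may take $\Gamma^2=10\ell\mu^2/M$, which is at least $c/M$. Since $\sqrt\ell\ge\tau\gg L^2$, Lemma 5.4 gives
$$\max(b-g)\le\big(C_\varepsilon M^{-d/(2d+2)}+o(1)\big)\sqrt\ell .$$
For large $M$ this is at most $\varepsilon\sqrt\ell/10$. Hence $g(x_1)\ge e^{-1}\sqrt\ell$, which proves (5.9).

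*Step 3: irregular levels contribute little.* Let $i=\lceil\log M\rceil$. If $j\ge1$ is irregular, then $\mu_{j+i}^2\ge(1+1/M)\mu_{j-1}^2$. Therefore
$$1/\mu_j\le CM\big(1/\mu_{j-1}-1/\mu_{j+i}\big).$$
By telescoping, the irregular indices contribute at most $C_\varepsilon/\mu_0$ to $S$.

Start from $\tilde r_0=rA$. Put $\tilde r_{j+1}=\tilde r_j+(1-\varepsilon)/\mu_j$ if $j$ is regular, and $\tilde r_{j+1}=\tilde r_j$ otherwise. By (5.8) and (5.9),
$$g^2\ge\ell_j\text{ on }B(z,\tilde r_j)\quad(j\le J),\qquad\tilde r_J\ge rA+(1-\varepsilon)S-C_\varepsilon/\mu_0. \tag{5.10}$$

*Step 4: no site can be avoided cheaply.* Suppose that $x\in B(z,\tilde r_J)$ and $t(\lambda^x-\lambda)<L$. Then there is an $f\ge0$ supported in $\Lambda$ with $f(x)=0$, $\|f\|^2=t$ and $E_V(f)<t\lambda+L$.

By (4.4), $\|f-g\|^2=o(t)$. So $f(y)\ge g(y)/2$ at some $y\in B(z,rA)$. The set $\{g>0\}$ is a connected component of $\{V<\infty\}\cap\Lambda$. On this set put $\psi=f/g$. Then (3.3) gives $\mathcal D_g(\psi)\le L$.

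Join $x$ to $z$ by a lattice path that always reduces a largest coordinate of the displacement from $z$. Each step lowers the distance to $z$ by at least $1/(2\sqrt d)$. Join $y$ to $z$ in the same way. By (5.10) and (5.2), the sum of $1/(g(x')g(y'))$ over the edges $\{x',y'\}$ of both paths is at most
$$\frac{CrA}{\ell_0}+C\sum_{j<J}\frac{1+1/\mu_j}{\ell_{j+1}}=O(1/a)+O\big(\ell_J^{-1/2}\big)=O(1/\tau).$$
Cauchy–Schwarz now gives $\frac14\le(\psi(y)-\psi(x))^2=O(L/\tau)$, a contradiction. Hence $r_{\rm in}\ge\lfloor\tilde r_J\rfloor$. ∎

### 5.4 Proof of Theorem 1.4

By regular variation, $\alpha_t^2\,\omega(yt/\alpha_t^d)\to y^{\gamma-1}$ for every $y>0$. By (3.6), $\chi\le C\alpha_t^{-2}$. On $\Omega$ we have $K\le3t\chi$, so $A\ge c\alpha_t$.

Take a subsequence as in Proposition 4.2. Part (a) gives $\omega(y_0\ell_*)<\chi\le C\alpha_t^{-2}$. Since $\gamma<1$, this rules out $A/\alpha_t\to\infty$. So we may assume that $A/\alpha_t\to\kappa\in(0,\infty)$. Then
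$$F(y)=\kappa^{2+d(1-\gamma)}y^\gamma-\text{const}\cdot y,\qquad y>0 .$$
Consequently $\kappa^{-d/2}G(\cdot/\kappa)$ minimizes (1.2), and hence equals $G_\gamma$. In particular $\kappa=1/\|\nabla G_\gamma\|_2$ and $\rho=\rho_\gamma/\kappa$ do not depend on the subsequence. Parts (2) and (3) now follow from Theorems 1.2 and 1.3.

For part (1), choose $\eta$ so small that $\omega(\ell_0)\ge2\chi$. Since $\lambda\le\chi$, we get $\omega(\ell_j)/2\le\mu_j^2\le\omega(\ell_j)$. By regular variation, $\omega(\ell_{j+1})\ge e^{1-\gamma}\omega(\ell_j)$ for all $j<J$ once $t$ is large. Hence $S\le C/\mu_0$.

By (5.4) and Proposition 4.2(c), $S\le\varepsilon\rho A$ for small $\eta$. So (5.5) gives $r_{\rm in}\ge(1-C\varepsilon)\rho_\gamma\alpha_t$ and $r_{\rm out}\le(1+C\varepsilon)\rho_\gamma\alpha_t$. The proof of Theorem 1.1 then gives $R_t/\alpha_t\to\rho_\gamma$. ∎

### 5.5 Technical claims

*Proof of Lemma 5.4.* For $\sigma\ge0$ let
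$$v=(b-\sigma-g)_+,\qquad U=\{v>0\},\qquad h=g+v,\qquad s=t/\|h\|^2\in[\tfrac12,1].$$
Write $N=|U|$ and $P=|\partial U|$, and assume that $U\ne\emptyset$. Let $\mathcal D_U$ be the Dirichlet sum over the edges with both endpoints in $U$.

*Step 1: an energy inequality.* Apply (3.7) to $\sqrt s\,h$, and bound $D(U)$ from below by testing with $\sqrt s\,g\mathbf 1_U$. Use $t\lambda=s\lambda\|h\|^2$ and $E_V(g)=\lambda\|g\|^2$. The potential cancels, and after dividing by $s$ we obtain
$$\mathcal D(g)-\mathcal D(h)-\theta\,\mathcal D_U(g)\le\sum_U\big[h^2w(sh^2)-g^2\hat w(sg^2)\big]+6LP .$$
We have $h\ge b-\sigma$ everywhere, with equality on $U$. So $\Delta h\ge\Delta b$ on $U$, and
$$\mathcal D(g)-\mathcal D(h)=\mathcal D(v)+2(v,\Delta h)\ge\mathcal D(v)+2(v,\Delta b).$$
Also $\mathcal D_U(g)\le2\mathcal D(v)+2\mathcal D_U(b)$. Applying (5.7) with $p=g(x)$ and $q=h(x)$ gives
$$\mathcal D(v)\le2\Gamma^2N+12LP. \tag{5.11}$$

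*Step 2: truncation.* Let $I(\sigma)=\sum_{\rm edges}|\nabla v|$ and $m(\sigma)=\sum v$. By the coarea formula, $I'=-P$ and $m'=-N$ almost everywhere. Cauchy–Schwarz and the $\ell^1$ Sobolev inequality give
$$I^2\le2dN\,\mathcal D(v),\qquad m\le CN^{1/d}I .$$
We split the values of $\sigma$ into two sets.

If $LP>\Gamma^2N$, then (5.11) gives $I\le CLP/\Gamma$. That is, $(\log I)'\le-c\Gamma/L$. Now $I(0)\le t^C$ and $I\ge\max v$. So the values $\sigma$ of this type with $\max v\ge1$ have total length at most $CL^2/\Gamma$.

If $LP\le\Gamma^2N$, then (5.11) gives $I\le C\Gamma N$, and so $m\le C\Gamma N^{1+1/d}$. That is,
$$\big(m^{1/(d+1)}\big)'\le-c\,\Gamma^{-d/(d+1)} .$$
The values $\sigma$ of this type have total length at most $C(\Gamma^dm(0))^{1/(d+1)}$.

Since $\max v\ge1$ for all $0\le\sigma\le\max(b-g)-1$, the lemma follows. ∎
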